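\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
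\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\crys}{\mathrm{crys}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}

\title{A Barth--Larsen Theorem for Hodge and Crystalline Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\setcounter{subsection}{0}
\setcounter{theorem}{0}

In this paper, $k$ denotes an algebraically closed field of characteristic $p>0$. Varieties are irreducible, and are defined over $k$ unless we say otherwise. We begin by recalling a theorem of Barth \cite{Barth} and Larsen \cite{Larsen} on complex varieties of small codimension:

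\begin{theorem}[Barth, Larsen]\label{classical}
Let $X \subseteq \PP^{n+c}_{\CC}$ be a smooth closed subvariety of dimension $n$. Then the restriction map $\HH^{i}(\PP^{n+c}_{\CC}, \Z) \to \HH^{i}(X, \Z)$ is an isomorphism for $i \leq n-c$.
\end{theorem}

By Hodge theory, the groups $\HH^{a}(X, \Omega^{b}_X)$ with $a+b \leq n-c$ are therefore the same as for projective space.

The problem of extending Theorem \ref{classical} to positive characteristic has been studied since the 1970s, and is solved for \'etale cohomology with coefficients of order prime to $p$ (see \S\ref{sec:HS}). For Hodge cohomology and integral crystalline cohomology it has, to our knowledge, remained open, even when $n$ is very large compared to $i$ and $c$. One difficulty is that $X$ is not known to lift to characteristic zero, or even modulo $p^2$, so that the usual vanishing theorems are unavailable. We prove that these forms of the theorem hold in every degree $i$, as soon as $n > ic$:

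\begin{theorem}\label{main}
Let $n,c \geq 1$, and let $X$ be a smooth closed subvariety of dimension $n$ in $\PP = \PP^{n+c}_k$. Let $i \geq 0$ be an integer satisfying $ic < n$. Then the restriction maps
\begin{align*}
\HH^{a}(\PP, \Omega^{b}_{\PP}) &\to \HH^{a}(X, \Omega^{b}_{X}) \qquad (a+b = i), \\
\HH^{i}_{\dR}(\PP/k) &\to \HH^{i}_{\dR}(X/k), \\
\HH^{i}_{\crys}(\PP/W(k)) &\to \HH^{i}_{\crys}(X/W(k))
\end{align*}
are isomorphisms. The corresponding maps in degree $i+1$ are injective, and $\HH^{i+1}_{\crys}(X/W(k))$ is torsion-free.
\end{theorem}

There is no hypothesis on $p$, on the degree of $X$, or on the existence of liftings. The proof rests on characteristic $p$ versions of two classical vanishing theorems. The first is the theorem of Kodaira--Akizuki--Nakano:

\begin{theorem}\label{mainkodaira}
Let $Y$ be a flag variety or an ordinary abelian variety. Let $X \subseteq Y$ be a smooth closed subvariety of dimension $n$ and codimension $c \geq 1$, and let $\calL$ be an ample line bundle on $X$. Then:
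\begin{itemize}
\item[$(1)$] The group $\HH^{a}(X, \calL^{-1})$ vanishes for $ac < n$.
\item[$(2)$] If $Y$ is a projective space, then $\HH^{a}(X, \Omega^{b}_X \otimes \calL^{-1})$ vanishes for $(a+b)c < n$.
\end{itemize}
\end{theorem}

Here a flag variety is a quotient of a reductive group by a reduced parabolic subgroup.

The second is the theorem of Le Potier \cite{LePotier}: if $\calE$ is an ample vector bundle of rank $c$ on a smooth complex projective variety $Y$ of dimension $n$, then $\HH^{a}(Y, \calE^{\vee}) = 0$ for $n \geq a+c$. In characteristic $p$, it is natural to ask for such a statement when $Y$ is Frobenius split and $\calE$ is $p$-ample (we recall both notions in \S\ref{sec:lepotier}), since for line bundles it then holds by the work of Mehta and Ramanathan \cite{MR}. We determine the exact threshold, which turns out to be different from the complex one:

\begin{theorem}\label{mainlepotier}
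Let $a$ and $c$ be positive integers.
\begin{itemize}
\item[$(1)$] Let $Y$ be a smooth projective Frobenius split variety of dimension $n > ac$, and let $\calE$ be a $p$-ample vector bundle of rank $c$ on $Y$. Then $\HH^{a}(Y, \calE^{\vee}) = 0$.
\item[$(2)$] There is a smooth projective Frobenius split variety $Y$ of dimension $ac$, and a $p$-ample vector bundle $\calE$ of rank $c$ on $Y$, for which $\HH^{a}(Y, \calE^{\vee}) \neq 0$.
\end{itemize}
\end{theorem}

\begin{warning}
The condition $ic<n$ of Theorem \ref{main} agrees with the condition $i \leq n-c$ of Theorem \ref{classical} when $i=1$ or $c=1$, but it is stronger when $i,c \geq 2$. We do not decide whether Theorem \ref{main} holds in the full range $i \leq n-c$. The general vanishing theorems that we use cannot be improved: besides Theorem \ref{mainlepotier}(2), we show that for every $a \geq 1$ a Grassmannian contains a smooth subvariety of codimension $2$ and dimension $2a$ on which Kodaira vanishing fails in degree $a$ (Proposition \ref{subexample}).
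\end{warning}

\subsection{Outline}

Let $X \subseteq \PP$ be as in Theorem \ref{main}, with normal bundle $\calN$. The Frobenius morphism of $X$ need not be split, but that of $\PP$ is. Consequently, the cohomology of a vector bundle on $X$ embeds into the cohomology of a vector bundle on the thickening $X_q$, obtained as the inverse image of $X$ under an iterate of the Frobenius of $\PP$. Passing to $X_q$ multiplies negative twists by $q$, which suggests applying Serre vanishing. However, $X_q$ itself grows with $q$: its structure sheaf is built from truncated symmetric powers of $\calN^{\vee}$, of unbounded degree. We therefore need a form of Serre vanishing which holds {\em simultaneously} for all bundles obtained from $\calN^{\vee}$ by applying a polynomial representation of $\GL_c$.

We prove such a statement in \S\ref{section.uniform} (Theorem \ref{uniform}). This is the main new ingredient, and is where the condition $ac<n$ arises. In \S\ref{section.split}, we combine it with Frobenius splitting to prove Theorems \ref{mainlepotier}(1) and \ref{mainkodaira}(1). In \S\ref{section.projective}, we specialize to projective space and prove Theorems \ref{main} and \ref{mainkodaira}(2); as an application, we show that the Brauer group of $X$ has no $p$-torsion when $n > 2c$. The examples are constructed in \S\ref{section.sharp}.

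\subsection{The Work of Hartshorne--Speiser and Lyubeznik}\label{sec:HS}

Ogus \cite{Ogus} gave an algebraic approach to Barth's theorem in characteristic zero, by relating the de Rham cohomology of $X$ to the cohomological dimension of $\PP - X$. In characteristic $p$, Peskine--Szpiro \cite{PS} and Hartshorne--Speiser \cite{HS} related this cohomological dimension to the action of Frobenius on $\HH^{a}(X, \calO_X)$; the use of the thickenings $X_q$ goes back to them. A bound on the cohomological dimension shows that Frobenius acts {\em nilpotently} on $\HH^{a}(X, \calO_X)$, but it does not show that this group vanishes. We will use one such bound, due to Huneke and Lyubeznik \cite{HL} and refining a theorem of Faltings \cite{Faltings}. What we add is that Frobenius also acts injectively.

Lyubeznik \cite{Ly} proved the analogue of Theorem \ref{classical} for \'etale cohomology with coefficients prime to $p$, and Fulton--Hansen \cite{FH} treated the \'etale fundamental group. These invariants are unchanged by universal homeomorphisms, whereas Hodge numbers and crystalline torsion are not.

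\subsection{The Work of Arapura}

Arapura \cite{Arapura} measures the positivity of a vector bundle $\calE$ by its {\em Frobenius amplitude} $\phi(\calE)$, defined through the cohomology of its iterated Frobenius pullbacks, and deduces vanishing theorems from bounds on $\phi(\calE)$. He proves that $\phi(\calE) < c$ when $\calE$ is the reduction, modulo a sufficiently large prime, of an ample bundle of rank $c$ in characteristic zero. Litt \cite{Litt} obtains bounds in fixed characteristic under lifting hypotheses. Our results show that an arbitrary $p$-ample bundle of rank $c$ on a smooth projective $n$-fold satisfies $\phi(\calE) \leq n - \lceil n/c \rceil$, and that equality can occur whenever $c$ divides $n$ (Remarks \ref{amplitude} and \ref{amplitudesharp}). In particular, there is no bound in terms of the rank alone.

\subsection{Other Related Works}

Hartshorne \cite{HarSmall} conjectured that $X$ is a complete intersection when $n > 2c$. For $i \geq 2$, Theorem \ref{main} establishes unconditionally a consequence of the characteristic $p$ form of this conjecture.

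Kodaira vanishing fails in characteristic $p$ by an example of Raynaud \cite{Raynaud}. Deligne and Illusie \cite{DI} proved it for varieties of dimension $\leq p$ which lift modulo $p^2$. Frobenius pullbacks of tautological bundles, which we use in \S\ref{section.sharp}, are a familiar source of counterexamples; see Gieseker \cite{Gieseker} and Lauritzen--Rao \cite{LR}. Bhatt, Blickle, Lyubeznik, Singh, and Zhang \cite{BBLSZ} prove a vanishing theorem for thickenings of a local complete intersection in all degrees below the dimension, but with a negative twist that grows linearly with the order of the thickening. Our argument requires the twist to be independent of that order.

\section{A Uniform Form of Serre Vanishing}\label{section.uniform}
\setcounter{subsection}{0}
\setcounter{theorem}{0}

Let $\calQ$ be a globally generated vector bundle of rank $c \geq 1$. In this section, we show that a single negative twist kills the low degree cohomology of every bundle obtained from $\calQ^{\vee}$ by a polynomial construction. We review these constructions in \S\ref{sec:poly} and state the result in \S\ref{sec:statement}, where we reduce it to the case of symmetric algebras. That case is treated in \S\ref{sec:sym}.

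\subsection{Polynomial Representations}\label{sec:poly}

We write $U = k^{c}$ for the standard representation of $\GL_c$. The letter $F$ denotes the absolute Frobenius morphism of any $k$-scheme.

\begin{definition}
A {\em polynomial representation} of $\GL_c$ is a finite-dimensional algebraic representation $\rho: \GL_c \to \GL(M)$ for which the entries of $\rho(g)$ are polynomials in the entries of $g$. It has {\em degree $w$} if these polynomials are homogeneous of degree $w$.
\end{definition}

Polynomial representations are closed under finite direct sums, tensor products, subrepresentations, and quotients.

\begin{construction}
Let $\calE$ be a vector bundle of rank $c$ and let $(M, \rho)$ be a polynomial representation. Applying $\rho$ to the transition matrices of $\calE$ gives a vector bundle $M(\calE)$. The functor $M \mapsto M(\calE)$ is exact and commutes with tensor products. If $M$ has degree $w$ and $\calL$ is a line bundle, then $M(\calE \otimes \calL) \simeq M(\calE) \otimes \calL^{w}$.
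\end{construction}

\begin{example}\label{examples}
Let $q = p^{e}$. We will use the following polynomial representations.
\begin{itemize}
\item[$(a)$] The symmetric power $\Sym^{j}(U)$ and the divided power $\Gamma^{j}(U) = \Sym^{j}(U^{\vee})^{\vee}$. Both have degree $j$.
\item[$(b)$] The {\em truncated symmetric power} $T^{j}_{q}$, defined as the degree $j$ part of $\Sym(U)/(u^{q} : u \in U)$. It has degree $j$, and vanishes for $j > c(q-1)$.
\item[$(c)$] For a polynomial representation $(M,\rho)$, the representation $M^{[q]}$ obtained by raising each entry of $\rho(g)$ to the $q$th power. We have $F^{e\ast}(M(\calE)) \simeq M^{[q]}(\calE)$.
\end{itemize}
\end{example}

\begin{lemma}\label{embed}
Every polynomial representation $M$ embeds into a finite direct sum of homogeneous components of $\Sym(U)^{\otimes c}$.
\end{lemma}

\begin{proof}
Let $R$ be the ring of polynomial functions on $c \times c$ matrices, with $\GL_c$ acting by $(hf)(g) = f(gh)$. As a graded representation, $R \simeq \Sym(U^{\oplus c}) \simeq \Sym(U)^{\otimes c}$. Sending $v \in M$ to the function $g \mapsto \rho(g)v$ defines an equivariant map $M \to R^{\oplus \dim M}$. Evaluating at $g=1$ shows that it is injective, and its image lies in finitely many degrees.
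\end{proof}

\subsection{The Vanishing Theorem}\label{sec:statement}

For the rest of this section, $Y$ is a smooth projective variety of dimension $n$ and $\calQ$ is a globally generated vector bundle of rank $c \geq 1$ on $Y$.

\begin{theorem}\label{uniform}
Let $\calL$ be an ample line bundle and $\calH$ a vector bundle on $Y$. Then there is an integer $t_0$ such that
\[ \HH^{a}(Y, M(\calQ^{\vee}) \otimes \calH \otimes \calL^{-t} \otimes \calM^{-1}) = 0 \]
for every polynomial representation $M$ of $\GL_c$, every nef line bundle $\calM$, every $t \geq t_0$, and every $a$ satisfying $ac < n$.
\end{theorem}

The point is that $t_0$ does not depend on $M$. This is possible because finitely many vanishing conditions control all symmetric powers at once:

\begin{proposition}\label{symvanish}
Let $\calG$ be a vector bundle on $Y$ satisfying the following condition:
\begin{itemize}
\item[$(\ast)$] For $b<n$, $0 \leq i < n$, and $0 \leq j \leq ic$, we have
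\[ \HH^{b}\bigl(Y, \textstyle\bigwedge^{j}( (\calQ^{\vee})^{\oplus i}) \otimes \calG\bigr) = 0. \]
\end{itemize}
Then $\HH^{a}(Y, \Sym(\calQ^{\vee})^{\otimes r} \otimes \calG) = 0$ for all $r \geq 1$ and all $a$ satisfying $ac<n$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{uniform} from Proposition \ref{symvanish}]
Fujita's vanishing theorem \cite{Fujita}, which holds in every characteristic, states that for each coherent sheaf $\calE$ on $Y$ there is an integer $t_0$ such that $\calE \otimes \calL^{t} \otimes \calM$ has no higher cohomology for $t \geq t_0$ and $\calM$ nef. Condition $(\ast)$ involves only finitely many bundles. By Serre duality, we can therefore choose $t_0$ so that $\calG = \calH \otimes \calL^{-t} \otimes \calM^{-1}$ satisfies $(\ast)$ for all $t \geq t_0$ and all nef $\calM$.

Fix such a $\calG$. We prove by induction on $a$, subject to $ac<n$, that $\HH^{a}(Y, M(\calQ^{\vee}) \otimes \calG) = 0$ for all polynomial representations $M$. This is trivial for $a<0$. By Lemma \ref{embed}, there is an exact sequence $0 \to M \to M' \to M'' \to 0$ of polynomial representations, where $M'$ is a finite sum of homogeneous components of $\Sym(U)^{\otimes c}$. It induces an exact sequence
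\[ \HH^{a-1}(Y, M''(\calQ^{\vee}) \otimes \calG) \to \HH^{a}(Y, M(\calQ^{\vee}) \otimes \calG) \to \HH^{a}(Y, M'(\calQ^{\vee}) \otimes \calG). \]
The first term vanishes by induction, and the last by Proposition \ref{symvanish}.
\end{proof}

\subsection{The Case of Symmetric Algebras}\label{sec:sym}

We prove Proposition \ref{symvanish} by combining two resolutions, one going to the right and one going to the left. We will use freely that cohomology on $Y$ commutes with arbitrary direct sums of quasi-coherent sheaves.

\begin{notation}
Choose a finite-dimensional vector space $V$ and an exact sequence of vector bundles
\[ 0 \to \calK \to V \otimes_k \calO_Y \to \calQ \to 0. \]
Set $\calA = \Sym(V^{\vee}) \otimes_k \calO_Y$ and $\calB = \Sym(\calK^{\vee})$. As an $\calO_Y$-module, $\calA$ is a direct sum of copies of $\calO_Y$.
\end{notation}

\begin{lemma}\label{cobar}
For each $r \geq 1$, there is an exact sequence of quasi-coherent sheaves
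\[ 0 \to \Sym(\calQ^{\vee})^{\otimes r} \to \calC^{0} \to \calC^{1} \to \calC^{2} \to \cdots \]
in which $\calC^{i}$ is a direct sum of copies of $\calB^{\otimes i}$.
\end{lemma}

\begin{proof}
The map of total spaces $V \times Y \to \calQ$ is a torsor under the vector group $\calK$. Its $(i+1)$-fold fiber power is therefore the product over $Y$ of $V \times Y$ with $i$ copies of $\calK$. The Amitsur complex of the algebra map $\Sym(\calQ^{\vee}) \to \calA$ thus takes the form
\[ \Sym(\calQ^{\vee}) \to \calC^{\bullet}_1 = (\calA \to \calA \otimes \calB \to \calA \otimes \calB^{\otimes 2} \to \cdots). \]
Locally on $Y$ the torsor has a section, so this augmentation is locally an $\calO_Y$-linear homotopy equivalence. The same is then true of its $r$th tensor power over $\calO_Y$. We take $\calC^{\bullet} = (\calC_1^{\bullet})^{\otimes r}$. Its term of degree $i$ is the sum, over all decompositions $i = i_1 + \cdots + i_r$, of the sheaves
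\[ \calA^{\otimes r} \otimes \calB^{\otimes i_1} \otimes \cdots \otimes \calB^{\otimes i_r} \simeq \calA^{\otimes r} \otimes \calB^{\otimes i}. \qedhere \]
\end{proof}

\begin{lemma}\label{koszul}
Suppose that $\calG$ satisfies $(\ast)$. If $b,i \geq 0$ and $b + ic < n$, then $\HH^{b}(Y, \calB^{\otimes i} \otimes \calG) = 0$.
\end{lemma}

\begin{proof}
The algebra $\calB^{\otimes i} = \Sym((\calK^{\vee})^{\oplus i})$ is the quotient of $\calA^{\otimes i}$ by the ideal generated by the subbundle of linear forms $(\calQ^{\vee})^{\oplus i}$, which has rank $ic$. It therefore has a Koszul resolution
\[ 0 \to \calD_{ic} \to \cdots \to \calD_{0} \to \calB^{\otimes i} \to 0, \qquad \calD_j = \textstyle\bigwedge^{j}((\calQ^{\vee})^{\oplus i}) \otimes \calA^{\otimes i}. \]
It suffices to check that $\HH^{b+j}(Y, \calD_j \otimes \calG) = 0$ for $0 \leq j \leq ic$. This follows from $(\ast)$, since $i<n$, $b+j<n$, and $\calA^{\otimes i}$ is a direct sum of copies of $\calO_Y$.
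\end{proof}

\begin{proof}[Proof of Proposition \ref{symvanish}]
Lemma \ref{cobar} gives a first quadrant spectral sequence
\[ E_1^{i,b} = \HH^{b}(Y, \calC^{i} \otimes \calG) \Rightarrow \HH^{i+b}(Y, \Sym(\calQ^{\vee})^{\otimes r} \otimes \calG). \]
If $i,b \geq 0$ and $i+b = a$, then $b + ic \leq ac < n$, so $E_1^{i,b} = 0$ by Lemma \ref{koszul}.
\end{proof}

\section{Frobenius Split Varieties and Their Subvarieties}\label{section.split}
\setcounter{subsection}{0}
\setcounter{theorem}{0}

Theorem \ref{uniform} applies only to sufficiently negative twists. We now remove this restriction with the help of a Frobenius splitting. In \S\ref{sec:lepotier} the splitting is defined on the variety itself. In \S\ref{sec:sub} it is defined only on an ambient variety, and is not assumed to be compatible with the subvariety in any way.

\subsection{Le Potier Vanishing}\label{sec:lepotier}

A variety $Y$ is {\em Frobenius split} if the map $\calO_Y \to F_{\ast} \calO_Y$ has an $\calO_Y$-linear retraction. Examples include flag varieties \cite{MR} and ordinary abelian varieties \cite{MS}. The following observation goes back to \cite{MR}:

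\begin{lemma}\label{splitting}
Let $Y$ be a Frobenius split variety and let $\calG$ be a quasi-coherent sheaf on $Y$. For all $a, e \geq 0$, the natural additive map $\HH^{a}(Y, \calG) \to \HH^{a}(Y, F^{e\ast} \calG)$ is injective.
\end{lemma}

\begin{proof}
The map $\calO_Y \to F^{e}_{\ast} \calO_Y$ has a retraction. Since $F^{e}$ is affine, tensoring with $\calG$ exhibits $\calG$ as a direct summand of $\calG \otimes F^{e}_{\ast} \calO_Y \simeq F^{e}_{\ast} F^{e\ast} \calG$, and the latter sheaf has the same cohomology as $F^{e\ast}\calG$.
\end{proof}

Following Hartshorne \cite{HarAmple}, we call a vector bundle $\calE$ on a projective variety {\em $p$-ample} if, for each coherent sheaf $\calG$, the sheaf $F^{e\ast} \calE \otimes \calG$ is globally generated for $e \gg 0$. For instance, the tensor product of a globally generated bundle with an ample line bundle is $p$-ample. Theorem \ref{mainlepotier}(1) is the case $M = U$ of the following:

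\begin{theorem}\label{lepotier}
Let $Y$ be a smooth projective Frobenius split variety of dimension $n$, let $\calE$ be a $p$-ample vector bundle of rank $c \geq 1$ on $Y$, and let $M$ be a polynomial representation of $\GL_c$ of degree $w>0$. Then $\HH^{a}(Y, M(\calE^{\vee})) = 0$ for $ac<n$.
\end{theorem}

\begin{proof}
Choose an ample line bundle $\calL$ and an integer $d$ for which $\calQ = F^{d\ast} \calE \otimes \calL^{-1}$ is globally generated. Let $M'$ be the representation obtained by raising the {\em coefficients} of the polynomials defining $M$ to the power $p^{d}$. It is polynomial of degree $w$, and
\[ F^{d\ast}(M(\calE^{\vee})) \simeq M'(F^{d\ast} \calE^{\vee}) \simeq M'(\calQ^{\vee}) \otimes \calL^{-w}. \]
For $q = p^{e}$, we obtain $F^{(d+e)\ast}(M(\calE^{\vee})) \simeq (M')^{[q]}(\calQ^{\vee}) \otimes \calL^{-wq}$. By Theorem \ref{uniform}, this bundle has no cohomology in degree $a$ when $e$ is large. Now apply Lemma \ref{splitting}.
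\end{proof}

\begin{remark}\label{amplitude}
The Frobenius amplitude $\phi(\calE)$ of \cite{Arapura} is the least integer $\ell \geq 0$ such that, for every vector bundle $\calH$, we have $\HH^{j}(Y, F^{e\ast}\calE \otimes \calH) = 0$ for $j > \ell$ and $e \gg 0$. Combining the preceding argument with Serre duality, we see that $\phi(\calE) \leq n - \lceil n/c \rceil$ for every $p$-ample bundle of rank $c$ on a smooth projective variety of dimension $n$. No Frobenius splitting is needed for this.
\end{remark}

\subsection{Kodaira Vanishing for Subvarieties}\label{sec:sub}

\begin{theorem}\label{subvanish}
Let $Y$ be a smooth projective Frobenius split variety, and let $X \subseteq Y$ be a smooth closed subvariety of dimension $n$ and codimension $c \geq 1$. Suppose that the normal bundle of $X$ has the form $\calN \simeq \calQ \otimes \calM$, where $\calQ$ is globally generated and $\calM$ is a nef line bundle. Then
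\[ \HH^{a}(X, M(\calQ^{\vee}) \otimes \calL^{-1}) = 0 \]
for every polynomial representation $M$ of $\GL_c$, every ample line bundle $\calL$ on $X$, and every $a$ satisfying $ac<n$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainkodaira}(1) from Theorem \ref{subvanish}]
Flag varieties and ordinary abelian varieties are Frobenius split and have globally generated tangent bundles. Hence $\calN$ is globally generated. Take $\calQ = \calN$, $\calM = \calO_X$, and $M$ the trivial representation.
\end{proof}

To prove Theorem \ref{subvanish}, we need to describe the effect of the Frobenius of $Y$ on sheaves supported on $X$.

\begin{notation}\label{thickening}
Let $\iota: X \hookrightarrow Y$ be the inclusion and let $\calI \subseteq \calO_Y$ be the ideal of $X$. For $q = p^{e}$, let $\calI^{[q]}$ be the ideal generated by the $q$th powers of the local sections of $\calI$, and let $X_q \subseteq Y$ be the closed subscheme that it defines. Thus $X_q$ is the inverse image of $X$ under $F^{e}: Y \to Y$, and $F^{e\ast}(\iota_{\ast}\calO_X) \simeq \calO_{X_q}$.
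\end{notation}

\begin{lemma}\label{filtration}
Let $\calE$ be a vector bundle on $X$. The $\calI$-adic filtration of $F^{e\ast}(\iota_{\ast} \calE)$ is finite, and its $j$th graded piece is $\iota_{\ast}( T^{j}_{q}(\calN^{\vee}) \otimes F^{e\ast} \calE)$.
\end{lemma}

\begin{proof}
First suppose that $\calE = \calO_X$. Multiplication gives a surjection from $\Sym(\calN^{\vee}) = \Sym(\calI/\calI^2)$ to the associated graded algebra of $\calO_Y/\calI^{[q]}$. It kills the $q$th powers of sections of $\calN^{\vee}$, and so factors through $\bigoplus_j T^{j}_q(\calN^{\vee})$. We can check that the resulting map is an isomorphism after completing at a closed point of $X$. There $\calI = (y_1, \ldots, y_c)$ in a power series ring $k[[x_1, \ldots, x_n, y_1, \ldots, y_c]]$, and both sides are free over $k[[x_1, \ldots, x_n]]$ on the monomials in $y_1, \ldots, y_c$ with all exponents less than $q$.

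In general, $F^{e\ast}(\iota_{\ast} \calE)$ is the pullback of $\calE$ along the map $X_q \to X$ induced by $F^{e}$. It is therefore a vector bundle on $X_q$ whose restriction to $X$ is $F^{e\ast} \calE$, and the claim follows from the case already treated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{subvanish}]
Set $\calE = M(\calQ^{\vee}) \otimes \calL^{-1}$. Let $t_0$ be the integer provided by Theorem \ref{uniform} for the variety $X$ and the bundles $\calQ$, $\calL$, and $\calH = \calO_X$. Choose $q = p^{e} \geq t_0$. By Lemma \ref{filtration}, the sheaf $F^{e\ast}(\iota_{\ast}\calE)$ has a finite filtration whose graded pieces are the direct images of the bundles
\[ T^{j}_q(\calN^{\vee}) \otimes F^{e\ast}\calE \simeq (T^{j}_{q} \otimes M^{[q]})(\calQ^{\vee}) \otimes \calL^{-q} \otimes \calM^{-j}, \qquad j \geq 0. \]
Since $T^{j}_q \otimes M^{[q]}$ is polynomial and $\calM^{j}$ is nef, none of these has cohomology in degree $a$. Hence $\HH^{a}(Y, F^{e\ast}(\iota_{\ast}\calE)) = 0$. By Lemma \ref{splitting}, the group $\HH^{a}(X, \calE) = \HH^{a}(Y, \iota_{\ast}\calE)$ vanishes as well.
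\end{proof}

\section{Subvarieties of Projective Space}\label{section.projective}
\setcounter{subsection}{0}
\setcounter{theorem}{0}

In this section, $X$ is a smooth closed subvariety of $\PP = \PP^{N}_k$, of dimension $n \geq 1$ and codimension $c = N-n \geq 1$. We let $s$ denote the largest integer satisfying $sc<n$, so that $0 \leq s < n$, and we use Notation \ref{thickening} with $Y = \PP$. We compare the cohomology of $X$ and $\PP$ for the structure sheaf in \S\ref{sec:structure} and for differential forms in \S\ref{sec:forms}. Theorem \ref{main} is deduced in \S\ref{sec:mainproof}.

By the Euler sequence, $\calQ = \calN(-1)$ is globally generated. Applying Theorem \ref{subvanish} with $\calM = \calO_X(1)$, we obtain:

\begin{corollary}\label{conormal}
Let $M$ be a polynomial representation of $\GL_c$ of degree $w$, and let $\calL$ be a line bundle on $X$ for which $\calL(w)$ is ample. Then $\HH^{a}(X, M(\calN^{\vee}) \otimes \calL^{-1}) = 0$ for $a \leq s$.
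\end{corollary}

Note that $\calL$ may be trivial when $w>0$.

\subsection{The Structure Sheaf}\label{sec:structure}

Corollary \ref{conormal} says nothing about $\calO_X$ itself. For that we use the following result of \cite{HL}, which is valid in every characteristic:

\begin{theorem}[Huneke--Lyubeznik]\label{HLbound}
Let $Z \subseteq \PP^{N}_k$ be an irreducible closed subset of codimension $c$, where $0<c<N$. Then $\HH^{j}(\PP^{N}_k - Z, \calG) = 0$ for every quasi-coherent sheaf $\calG$ and every $j \geq N - \lfloor (N-1)/c \rfloor$.
\end{theorem}

\begin{proposition}\label{structure}
The group $\HH^{a}(X, \calO_X)$ vanishes for $0 < a \leq s$.
\end{proposition}

\begin{proof}
For $q = p^{e}$, consider the maps
\[ \HH^{a}(X, \calO_X) \xrightarrow{\alpha_q} \HH^{a}(X_q, \calO_{X_q}) \xrightarrow{\beta_q} \HH^{a}(X, \calO_X), \]
where $\alpha_q$ is pullback along $F^{e}$ and $\beta_q$ is restriction. The map $\alpha_q$ is injective by Lemma \ref{splitting}. By Lemma \ref{filtration}, the kernel of $\calO_{X_q} \to \calO_X$ has a finite filtration with graded pieces $T^{j}_q(\calN^{\vee})$ for $j \geq 1$. These have no cohomology in degree $a$ by Corollary \ref{conormal}, so $\beta_q$ is also injective. It remains to show that $\beta_q = 0$ for large $q$.

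The ideals $\calI^{[q]}$ are cofinal with the powers of $\calI$. Serre duality on $\PP$ therefore gives
\[ \varinjlim_{q} \HH^{a}(X_q, \calO_{X_q})^{\vee} \simeq \varinjlim_{q} \Ext^{N-a}_{\PP}(\calO_{X_q}, \omega_{\PP}) \simeq \HH^{N-a}_{X}(\PP, \omega_{\PP}), \]
where the transition maps are dual to the restriction maps. The last group sits in an exact sequence
\[ \HH^{N-a-1}(\PP - X, \omega_{\PP}) \to \HH^{N-a}_{X}(\PP, \omega_{\PP}) \to \HH^{N-a}(\PP, \omega_{\PP}). \]
The third term vanishes because $a>0$. The inequality $ac<n$ can be rewritten as $(a+1)c \leq N-1$, so the first term vanishes by Theorem \ref{HLbound}. The direct limit is thus zero. Its initial term $\HH^{a}(X, \calO_X)^{\vee}$ is finite-dimensional, so $\beta_q^{\vee} = 0$ for large $q$.
\end{proof}

\begin{corollary}\label{ideal}
We have $\HH^{a}(\PP, \calI(-m)) = 0$ for all $m \geq 0$ and $a \leq s+1$.
\end{corollary}

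\begin{proof}
The case $a=0$ is clear. For $1 \leq a \leq s+1$ we have $0<a<N$, so $\HH^{a}(\PP, \calI(-m))$ is the cokernel of
\[ \HH^{a-1}(\PP, \calO_{\PP}(-m)) \to \HH^{a-1}(X, \calO_X(-m)). \]
The target vanishes for $m>0$ by Corollary \ref{conormal}, and for $m=0$ and $a>1$ by Proposition \ref{structure}. For $m=0$ and $a=1$, the map is bijective because $X$ is a projective variety.
\end{proof}

\subsection{Differential Forms}\label{sec:forms}

Let $\calJ^{b}$ denote the kernel of the surjection $\Omega^{b}_{\PP} \to \iota_{\ast}\Omega^{b}_X$. The comparison of Hodge cohomology amounts to the following:

\begin{proposition}\label{relative}
The group $\HH^{a}(\PP, \calJ^{b})$ vanishes for $a+b \leq s+1$.
\end{proposition}

We use two standard resolutions, which are exact in every characteristic.

\begin{lemma}\label{euler}
Let $\calG$ be a coherent sheaf on $\PP$ and let $r$ be an integer. Suppose that $\HH^{a}(\PP, \calG(-m)) = 0$ for all $m \geq 0$ and $a \leq r$. Then $\HH^{a}(\PP, \calG \otimes \Omega^{b}_{\PP}) = 0$ for all $b \geq 0$ and $a \leq r$.
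\end{lemma}

\begin{proof}
Truncating the Koszul complex of the homogeneous coordinates gives an exact sequence
\[ 0 \to \Omega^{b}_{\PP} \to \calO_{\PP}(-b)^{\oplus \binom{N+1}{b}} \to \cdots \to \calO_{\PP}(-1)^{\oplus (N+1)} \to \calO_{\PP} \to 0. \]
It is locally split, so it remains exact after tensoring with $\calG$. This gives a right resolution of $\calG \otimes \Omega^{b}_{\PP}$ by sheaves with no cohomology in degrees $\leq r$.
\end{proof}

\begin{lemma}\label{divided}
For each $b \geq 0$, there is an exact sequence of vector bundles on $X$
\[ 0 \to \calD_{b} \to \cdots \to \calD_1 \to \calD_0 \to \Omega^{b}_X \to 0, \qquad \calD_j = \Gamma^{j}(\calN^{\vee}) \otimes \Omega^{b-j}_{\PP}|_{X}, \]
in which $\calD_0 \to \Omega^b_X$ is the restriction map.
\end{lemma}

\begin{proof}
Let $\calT$ be the restriction to $X$ of the tangent bundle of $\PP$. The surjection $\calT \to \calN$, with kernel the tangent bundle $\calT_X$, defines a Koszul complex
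\[ 0 \to \textstyle\bigwedge^{b} \calT_X \to \bigwedge^{b} \calT \to \bigwedge^{b-1} \calT \otimes \calN \to \cdots \to \Sym^{b}(\calN) \to 0. \]
Locally we can write $\calT = \calT_X \oplus \calN$. Exactness then follows from the fact that $\bigwedge^{\bullet}\calN \otimes \Sym(\calN)$ is a resolution of $\calO_X$. Dualizing gives the desired sequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{relative}]
Let $\calK^{b}$ be the kernel of $\calD_0 \to \Omega^{b}_X$, so that there is an exact sequence
\[ 0 \to \calI \otimes \Omega^{b}_{\PP} \to \calJ^{b} \to \iota_{\ast}\calK^{b} \to 0. \]
The first term has no cohomology in degrees $\leq s+1$, by Corollary \ref{ideal} and Lemma \ref{euler}. For $j \geq 1$, Corollary \ref{conormal} shows that $\iota_{\ast}\Gamma^{j}(\calN^{\vee})$ satisfies the hypothesis of Lemma \ref{euler} with $r=s$. Hence $\calD_j$ has no cohomology in degrees $\leq s$. In particular, $\HH^{a+j-1}(X, \calD_j) = 0$ for $1 \leq j \leq b$, since $a+b-1 \leq s$. The resolution $0 \to \calD_b \to \cdots \to \calD_1 \to \calK^{b} \to 0$ now gives $\HH^{a}(X, \calK^{b}) = 0$.
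\end{proof}

\begin{proof}[Proof of Theorem \ref{mainkodaira}(2)]
Let $\calL$ be ample on $X$ and suppose that $a+b \leq s$. For every $j \geq 0$, Corollary \ref{conormal} shows that $\iota_{\ast}(\Gamma^{j}(\calN^{\vee}) \otimes \calL^{-1})$ satisfies the hypothesis of Lemma \ref{euler} with $r=s$. Hence $\HH^{a+j}(X, \calD_j \otimes \calL^{-1}) = 0$ for $0 \leq j \leq b$. By Lemma \ref{divided}, it follows that $\HH^{a}(X, \Omega^{b}_X \otimes \calL^{-1}) = 0$.
\end{proof}

\subsection{Proof of the Barth--Larsen Theorem}\label{sec:mainproof}

\begin{proof}[Proof of Theorem \ref{main}]
The hypothesis $ic<n$ means that $i \leq s$. By Proposition \ref{relative}, the map $\HH^{a}(\PP, \Omega^{b}_{\PP}) \to \HH^{a}(X, \Omega^{b}_X)$ is bijective for $a+b \leq s$ and injective for $a+b = s+1$.

The sheaves $\calJ^{b}$ form a subcomplex $\calJ^{\bullet}$ of the de Rham complex of $\PP$. Proposition \ref{relative} shows that its hypercohomology vanishes in degrees $\leq s+1$. This proves the assertions about de Rham cohomology.

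For a smooth proper $k$-scheme $Z$, crystalline cohomology is computed by a perfect complex $R\Gamma_{\crys}(Z/W(k))$, whose derived reduction modulo $p$ is functorially isomorphic to $R\Gamma_{\dR}(Z/k)$ (see \cite[\S 7]{BO}). Let $C$ be the cone of
\[ R\Gamma_{\crys}(\PP/W(k)) \to R\Gamma_{\crys}(X/W(k)). \]
Then $C \otimes^{L}_{W(k)} k \simeq R\Gamma(\PP, \calJ^{\bullet})[1]$ has no cohomology in degrees $\leq s$. Using the exact sequences
\[ 0 \to \HH^{j}(C)/p \to \HH^{j}(C \otimes^{L}_{W(k)} k) \to \HH^{j+1}(C)[p] \to 0 \]
and Nakayama's lemma, we find that $\HH^{j}(C) = 0$ for $j \leq s$ and that $\HH^{s+1}(C)$ is torsion-free. The restriction map on crystalline cohomology is therefore bijective in degrees $\leq s$, and injective with torsion-free cokernel in degree $s+1$. Since the crystalline cohomology of $\PP$ is torsion-free, so is that of $X$ in degrees $\leq s+1$.
\end{proof}

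\subsection{Application: The Brauer Group}

\begin{corollary}\label{brauer}
If $n>2c$, then the Brauer group $\HH^{2}_{\text{\rm\'et}}(X, \Gm)$ has no $p$-torsion.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, the groups $\HH^{1}(X, \calO_X)$, $\HH^{2}(X, \calO_X)$, and $\HH^{0}(X, \Omega^{1}_X)$ vanish, and $\HH^{1}(X, \Omega^{1}_X)$ has dimension $1$. Let $B^{1} \subseteq Z^{1} \subseteq \Omega^1_X$ be the sheaves of exact and closed forms, and let $\mathrm{C}$ be the Cartier operator. There are exact sequences of \'etale sheaves (see \cite[Chapter 0, \S 2]{Illusie})
\begin{gather*}
0 \to \calO_X \xrightarrow{F} \calO_X \to B^{1} \to 0, \qquad 0 \to B^{1} \to Z^{1} \xrightarrow{\mathrm{C}} \Omega^{1}_X \to 0, \\
0 \to \Gm/p \to Z^{1} \xrightarrow{1-\mathrm{C}} \Omega^{1}_X \to 0.
\end{gather*}
The first gives $\HH^{1}(X, B^{1}) = 0$. By the second, the $p^{-1}$-linear map $\mathrm{C}: \HH^{1}(X, Z^{1}) \to \HH^{1}(X, \Omega^{1}_X)$ is injective, so its source has dimension at most $1$. The third identifies $\HH^{1}_{\text{\rm\'et}}(X, \Gm/p)$ with the kernel of $1-\mathrm{C}$ on $\HH^{1}(X, Z^{1})$. An equation $ux = v x^{1/p}$ with $v \neq 0$ has at most $p$ solutions in $k$, so this kernel has at most $p$ elements. Finally, there is an exact sequence
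\[ 0 \to \Pic(X)/p \to \HH^{1}_{\text{\rm\'et}}(X, \Gm/p) \to \HH^{2}_{\text{\rm\'et}}(X, \Gm)[p] \to 0. \]
Its first term is nonzero, because the degree is a nonzero homomorphism $\Pic(X) \to \Z$. Hence its last term vanishes.
\end{proof}

\section{Sharpness of the Vanishing Theorems}\label{section.sharp}
\setcounter{subsection}{0}
\setcounter{theorem}{0}

We now show that the strict inequality $ac<n$ in Theorems \ref{lepotier} and \ref{subvanish} cannot be replaced by $ac \leq n$. Both families of examples come from Grassmannians, and exist in every positive characteristic.

\subsection{Vector Bundles on Grassmannians}

\begin{notation}\label{grass}
Fix integers $r,c \geq 1$ and a vector space $V$ of dimension $r+c$. Let $G$ be the Grassmannian of $r$-dimensional subspaces of $V$, with tautological sequence $0 \to \calK \to V \otimes_k \calO_G \to \calQ \to 0$ and very ample line bundle $\calO_G(1) = \det \calQ$. The variety $G$ is Frobenius split, of dimension $rc$. For $e \geq 0$, set
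\[ \calE_e = F^{e\ast}\calQ \otimes \calO_G(1). \]
This bundle has rank $c$, and is $p$-ample because $F^{e\ast}\calQ$ is globally generated.
\end{notation}

Theorem \ref{mainlepotier}(2) follows from the next result, with $r=a$.

\begin{proposition}\label{bundleexample}
If $q = p^{e} \geq r$, then $\HH^{r}(G, \calE_e^{\vee}) \neq 0$.
\end{proposition}

\begin{proof}
Let $G'$ be the Grassmannian of $(r+1)$-dimensional subspaces of $V$, with tautological subbundle $\calK'$ and quotient bundle $\calQ'$. Let $Z$ be the variety of flags $\calK \subseteq \calK'$, with projections $\pi: Z \to G$ and $\pi': Z \to G'$. Since $\pi$ is a projective bundle, $\HH^{r}(G, \calE_e^{\vee}) \simeq \HH^{r}(Z, \pi^{\ast}\calE_e^{\vee})$.

The map $\pi'$ is the $\PP^{r}$-bundle of rank one quotients of $\calK'$, with tautological quotient $\calL = \calK'/\calK$. Omitting pullbacks from the notation, its relative canonical bundle is $\omega_{\pi'} \simeq \calL^{-r-1} \otimes \det \calK'$. The exact sequence $0 \to \calL \to \calQ \to \calQ' \to 0$ gives $(\det \calQ)^{-1} \simeq \calL^{-1} \otimes \det \calK'$. Dualizing that sequence, pulling back by $F^{e}$, and twisting by $(\det \calQ)^{-1}$, we obtain
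\[ 0 \to F^{e\ast}(\calQ')^{\vee} \otimes \det\calK' \otimes \calL^{-1} \to \pi^{\ast}\calE_e^{\vee} \to \calL^{-q-1} \otimes \det\calK' \to 0. \]
The first term is the tensor product of $\calL^{-1}$ with a bundle pulled back from $G'$, so it is annihilated by $R\pi'_{\ast}$. The last term is $\omega_{\pi'} \otimes \calL^{-(q-r)}$. Since $q \geq r$, relative duality identifies its derived direct image with $\Sym^{q-r}(\calK')^{\vee}[-r]$. Therefore
\[ \HH^{r}(G, \calE_e^{\vee}) \simeq \HH^{0}(G', \Sym^{q-r}(\calK')^{\vee}). \]
The bundle $\Sym^{q-r}(\calK')$ is a nonzero subbundle of a trivial bundle, so its dual has a nonzero global section.
\end{proof}

\begin{remark}\label{amplitudesharp}
Suppose that $p^{e} \geq r$. By Lemma \ref{splitting} and Serre duality, $\HH^{rc-r}(G, F^{d\ast}\calE_e \otimes \omega_G)$ is nonzero for every $d \geq 0$. Thus $\phi(\calE_e) = rc - r$, which attains the bound of Remark \ref{amplitude}.
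\end{remark}

\subsection{Subvarieties of Codimension Two}

\begin{proposition}\label{subexample}
For every $a \geq 1$, there is a Grassmannian $G$ and a smooth closed subvariety $X \subseteq G$, of codimension $2$ and dimension $2a$, such that
\[ \HH^{a}(X, \calO_X(1-p)) \neq 0 \qquad \text{and} \qquad \HH^{a}(X, \calO_X) \neq 0. \]
Moreover, $X$ is the zero scheme of a section of a $p$-ample bundle of rank $2$.
\end{proposition}

\begin{proof}
Use Notation \ref{grass} with $c=2$ and $r = a+1$. Choose $e$ with $p^{e} \geq r$, and set $\calE = \calE_{e+1}$. As the tensor product of a globally generated bundle with a very ample line bundle, $\calE$ has enough global sections to generate its $1$-jets at every point. The sections which vanish at a given point and have non-surjective derivative there consequently form a subset of codimension $2 + (2r-1) > \dim G$. The zero scheme $X$ of a general section is therefore smooth of codimension $2$ (or empty), and its ideal has a Koszul resolution
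\[ 0 \to \det \calE^{\vee} \to \calE^{\vee} \to \calI \to 0. \]

Inverses of ample line bundles on $G$ have no cohomology in degrees less than $2r$ (Theorem \ref{lepotier}), and $\calO_G$ has no higher cohomology. For $m \geq 0$, we thus obtain an injection and a surjection
\[ \HH^{r}(G, \calE^{\vee}(-m)) \hookrightarrow \HH^{r}(G, \calI(-m)) \twoheadleftarrow \HH^{r-1}(X, \calO_X(-m)). \]
For $m=0$, the group on the left is nonzero by Proposition \ref{bundleexample}. For $m = p-1$, we have $\calE^{\vee}(-m) \simeq F^{\ast}(\calE_e^{\vee})$, so it is nonzero by Proposition \ref{bundleexample} and Lemma \ref{splitting}. This proves both nonvanishing statements, and shows in particular that $X$ is nonempty.

Finally, since $r \geq 2$, Theorem \ref{lepotier} gives $\HH^{1}(G, \calE^{\vee}) = \HH^{2}(G, \det\calE^{\vee}) = 0$. Hence $\HH^{1}(G, \calI) = 0$, and $X$ is connected.
\end{proof}

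\begin{remark}
Over $\CC$, Sommese's Lefschetz theorem \cite{Sommese} implies that a smooth zero scheme $X \subseteq G$, of the expected codimension, of a section of an ample bundle satisfies $\HH^{j}(X, \calO_X) = 0$ for $0<j<\dim X$. Proposition \ref{subexample} shows that in characteristic $p$ this can fail already for $j = \frac{1}{2}\dim X$.
\end{remark}

\end{document}
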